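# Chain Integrals and Infinite Unramified Cohomology of Projective Hypersurfaces and Their Mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A domainwall tension of an $n$-fold is the integral of a holomorphic $n$-form over a chain whose boundary lies in complex codimension at least two. Such chains define classes in the unramified cohomology of degree $n$. In this paper, we prove that this group has infinite rank, and is infinite modulo every prime, for every smooth member of the Dwork family of dimension $n\geq3$ and for its mirror quotient. No genericity of the parameter is required. The same holds for all Fermat hypersurfaces of dimension $n\geq 3$ that are not Fano, and for the mirrors of Calabi-Yau complete intersections. This gives an analogue of Clemens' infinite generation theorem in all dimensions, with explicit examples over $\mathbb Q$. In the appendix, we show by direct integration that six mirror families of Calabi-Yau 5-folds have Griffiths groups of infinite rank.

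## 1 Introduction

Open mirror symmetry expresses numbers of holomorphic disks as integrals over chains. Walcher [Wa] found the first compact example for the real quintic, and Morrison and Walcher [MW] identified the relevant chain. Its boundary is the difference of two curves on the mirror quintic. Jinzenji and Shimizu [JS] extended the computation to the Fermat Calabi-Yau hypersurface $M_k^k$ of any odd degree $k\geq5$, using a chain on the mirror $W_k^k$ bounded by two algebraic cycles $C_\pm$. The resulting formula for the disk invariants is a theorem of Popa and Zinger [PZ]. These works provide one chain in each odd dimension. We ask how many independent chains with boundary in codimension at least two there are.

For 3-folds, this is a classical question about curves. Griffiths [Gr] used chain integrals to separate homological from algebraic equivalence. Clemens [Cl] proved that the quotient, the Griffiths group, has infinite rank for a very general quintic. Voisin [Voi] extended this to very general deformations of non-rigid Calabi-Yau 3-folds. By Bloch and Ogus [BO], these theorems say that the unramified cohomology $H^3_{nr}(X,\mathbb Q)$ is infinite dimensional.

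Finite coefficients and special parameters are harder. Schoen [Sc3] found the first varieties with infinite Chow groups modulo a prime $\ell$. Totaro [To] treated all $\ell$ for very general abelian 3-folds. Scavia [Sca] treated all $\ell>5$ for the cube of the Fermat cubic curve over $\overline{\mathbb Q}$. Infiniteness of related groups in higher dimensions is studied in [Hu, AZ]. We know of no published infiniteness result for $H^n_{nr}$ of Calabi-Yau hypersurfaces of dimension $n\geq4$.

Our geometric setting is the following. We consider smooth hypersurfaces of degree $k$ and dimension $n=N-2$ of the form
$$\{X_1^k+X_2^k+X_3^k+X_4^k+P(X_1X_2X_3X_4,\,X_5,\dots,X_N)=0\}\subset \mathbb{CP}^{N-1},\qquad k\geq N\geq5. \tag{1}$$
They include the Fermat hypersurfaces $M_N^k$ with $k\ge N$. They also include every smooth member of the Dwork family
$$X_1^k+\dots+X_k^k-k\psi X_1\cdots X_k=0,\qquad \psi^k\neq1, \tag{2}$$
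whose quotient by $(\mathbb Z/k)^{k-2}$ is $W_k^k$. Our main result is:

> *For every smooth hypersurface (1), and for every smooth projective model of $W_k^k$, the space $H^n_{nr}(X,\mathbb Q)$ is infinite dimensional, and $H^n_{nr}(X,\mathbb Z/\ell)$ is infinite for every prime $\ell$.*

It follows that the unramified Witt group and a higher Chow group modulo $\ell$ are infinite. We deduce the result from a general theorem on varieties swept out by squares of varying elliptic curves.

Our chains are bounded by families of graphs of complex multiplications. For 3-folds these cycles go back to Schoen [Sc1], who also studied their $\ell$-adic Abel-Jacobi images over finite fields [Sc2]. We choose the complex multiplication by Chebotarev's theorem and the canonical lift. The choice is made so that a Galois automorphism changes the chain by a prescribed closed cycle modulo a power of $\ell$. The Hodge-Tate decomposition then shows that this cycle survives on every Zariski open set. Using $\ell$-adic Hodge theory for this purpose is an idea of Bloch and Esnault [BE], developed further in [To, FKW, Sca]. The version proved here needs no good reduction.

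For $n\geq4$, the boundaries in the main theorem are families of curves rather than middle-dimensional algebraic cycles. We do not determine the Griffiths group of $W_k^k$ for $k\geq7$. For the mirrors of six Calabi-Yau complete intersections of dimension 5, however, we do construct infinitely many independent middle-dimensional cycles.

The paper is organized as follows. In Section 2, we relate chains to unramified cohomology and state the general theorem. In Section 3, we apply it to hypersurfaces and mirror manifolds. Section 4 contains its proof. Appendix A treats the 5-folds.

## 2 Chains and Unramified Cohomology

Let $X$ be a smooth connected complex projective variety of dimension $n$, and let $A$ be $\mathbb Z$, $\mathbb Q$ or $\mathbb Z/m$. For a closed algebraic subset $W$, Lefschetz duality gives $H_n(X,W;A)=H^n(X\setminus W,A)$. We set
$$H^n(\mathbb C(X),A):=\varinjlim_{W\neq X}H^n(X\setminus W,A).$$

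**Definition 1.** The unramified cohomology $H^n_{nr}(X,A)\subset H^n(\mathbb C(X),A)$ consists of the classes whose residue in $H^{n-1}(\mathbb C(D),A)$ vanishes for every prime divisor $D\subset X$. We write $\mathcal N(X):=H^n_{nr}(X,\mathbb Z)$.

If $W$ has codimension at least two, every $n$-chain $\Gamma$ with boundary in $W$ defines an element of $\mathcal N(X)$. For a holomorphic $n$-form $\Omega$, the integral $\int_\Gamma\Omega$ depends only on this element. The domainwall tension of [JS] is the case $W=C_+\cup C_-$.

We use three standard facts [BO, CT, CTV].

1. $H^n_{nr}$ is a birational invariant. A generically finite dominant rational map $f$ induces maps $f^*$ and $f_*$ on the cohomology of function fields. They preserve unramified classes, and $f_*f^*=\deg f$.
2. We have $H^n(\mathbb C(X),\mathbb Z/m)=H^n(\mathbb C(X),\mathbb Z)/m$, since a smooth affine $n$-fold has no cohomology in degree $n+1$.
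3. The groups $H^i(\mathbb C(Y),\mathbb Z)$ are torsion free for all $Y$ and $i$. This consequence of the Bloch-Kato conjecture is [CTV, Théorème 3.1].

By the third fact, $\mathcal N(X)$ is torsion free and saturated in $H^n(\mathbb C(X),\mathbb Z)$. Hence
$$\mathcal N(X)/\ell\hookrightarrow H^n_{nr}(X,\mathbb Z/\ell),\qquad \dim_{\mathbb F_\ell}\mathcal N(X)/\ell\ \leq\ \dim_{\mathbb Q}H^n_{nr}(X,\mathbb Q). \tag{3}$$

**Definition 2.** We say that $X$ is *of Kuga type* if there are a variety $T$ of dimension $n-2$, an elliptic curve $\mathcal E\to T$ with non-constant $j$-invariant, and a dominant rational map $\mathcal E\times_T\mathcal E\dashrightarrow X$.

**Theorem 1.** *Let $X$ be of Kuga type, of dimension $n\geq3$, with $H^0(X,\Omega_X^n)\neq0$. Then $\mathcal N(X)/\ell$ is infinite for every prime $\ell$.*

The proof is given in Section 4.

**Corollary 1.** *Let $X'$ be a smooth projective $n$-fold with a dominant rational map to a variety $X$ as in Theorem 1. Then the following hold for every prime $\ell$.*

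*(i) $H^n_{nr}(X',\mathbb Q)$ is infinite dimensional, and $H^n_{nr}(X',\mathbb Z/\ell)$ is infinite.*

*(ii) The higher Chow group $CH^{n-1}(X',n-3;\mathbb Z/\ell)$ is infinite. For $n=3$, this group is $CH^2(X')/\ell$.*

*(iii) The unramified Witt group of $\mathbb C(X')$ is infinite.*

*proof)* Let $\ell^t$ be the exact power of $\ell$ dividing the degree of $f:X'\dashrightarrow X$. Suppose that $\mathcal N(X')/\ell$ is finite. Then so is $\mathcal N(X')/\ell^{t+1}$. Its image under $f_*$ contains $\ell^t\mathcal N(X)/\ell^{t+1}\mathcal N(X)\cong\mathcal N(X)/\ell$, which contradicts Theorem 1. Now (i) follows from (3).

By the Beilinson-Lichtenbaum theorem [Voe], the motivic complex $\mathbb Z/\ell(n-1)$ is the truncation in degrees $\leq n-1$ of the derived direct image of $\mu_\ell^{\otimes(n-1)}$ on the Zariski site. This gives an exact sequence
$$H^n(X',\mathbb Z/\ell)\to H^n_{nr}(X',\mathbb Z/\ell)\to H^{n+1}_{\mathcal M}(X',\mathbb Z/\ell(n-1))=CH^{n-1}(X',n-3;\mathbb Z/\ell),$$
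and (ii) follows.

For a function field $F$ of transcendence degree $i$ over $\mathbb C$, the Milnor conjecture [OVV] identifies the ideal $I^i(F)$ of the Witt ring with $H^i(F,\mathbb Z/2)$. This is compatible with residues, so (iii) follows from (i). $\Box$

**Remark 1.** Unramified cohomology with finite coefficients is unchanged by extensions of algebraically closed fields [CT, Theorem 4.4.1]. If $X'$ is defined over $\overline{\mathbb Q}$, the group $H^n_{nr}(X'_{\overline{\mathbb Q}},\mathbb Z/\ell)$ is therefore already infinite.

## 3 Projective Hypersurfaces and Their Mirrors

For a sequence $\mathbf k=(k_1,\dots,k_r)$ of integers $k_j\geq2$ and for $z\neq0$, we put
$$Y^{\mathbf k}_z:=\Big\{(y_{j,i})\ \Big|\ \sum_{i=1}^{k_j}y_{j,i}=1\ \ (j=1,\dots,r),\quad \prod_{j,i}y_{j,i}=z\Big\}. \tag{4}$$
Its dimension is $n=\sum_j(k_j-1)-1$. For $z\neq z_*:=\prod_j k_j^{-k_j}$, it is birational to the Calabi-Yau mirror of the complete intersection of multidegree $\mathbf k$ [BB]. We denote any smooth projective model by $W_z^{\mathbf k}$. The residue of the invariant volume form of the torus extends to a non-zero holomorphic $n$-form on $W_z^{\mathbf k}$. For $\mathbf k=(k)$ and $z=(k\psi)^{-k}$, this variety is birational to $W_k^k$.

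There are three cases with $n=2$, namely $\mathbf a=(4),\ (2,3),\ (2,2,2)$.

**Lemma 1.** *Let $\mathbf a$ be one of these three sequences. Over a finite extension of $\mathbb C(u)$, the surface $Y_u^{\mathbf a}$ is dominated by $E\times E$, where $E$ is an elliptic curve with non-constant $j$-invariant.*

*proof)* These surfaces are the fibers of the Landau-Ginzburg models of the Fano 3-folds of index one and multidegree $\mathbf a$. For transcendental $u$, they are birational to K3 surfaces $S_u$ of Picard number 19 [ILP].

By [Mo, Corollary 6.4], $S_u$ has a Shioda-Inose structure. The associated abelian surface $A$ has the same transcendental lattice as $S_u$. By the Kummer sandwich theorem [Ma], a K3 surface with a Shioda-Inose structure is dominated by the associated Kummer surface. Hence $A$ dominates $S_u$.

The periods of $S_u$ satisfy a third order hypergeometric equation with maximally unipotent monodromy at $u=0$. Its regular solution is
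$$\varpi(u)=\sum_{d\geq0}\prod_j\frac{(a_jd)!}{(d!)^{a_j}}\,u^d. \tag{5}$$
So the transcendental lattice contains a non-zero isotropic vector. Since $H^2(A,\mathbb Q)$ is a sum of three hyperbolic planes, the Néron-Severi lattice of $A$ contains one too. Thus $A$ contains an elliptic curve $E$. Having Picard number 3, it is isogenous to $E\times E$.

We specialize the resulting dominant map to one defined over $\overline{\mathbb Q(u)}$. The $j$-invariant is non-constant because the monodromy on the transcendental lattice is infinite. $\Box$

**Theorem 2.** *The conclusions (i), (ii), (iii) of Corollary 1 hold for:*

*(a) every smooth hypersurface (1), in particular for every member of (2) with $k\geq5$;*

*(b) every $W_z^{\mathbf k}$ of dimension $n\geq3$ with $z\neq0,z_*$, and every smooth projective model of $W_k^k$ with $k\geq5$, $\psi^k\ne1$.*

*proof)* By Lemma 1, a variety is of Kuga type if it is birational to the pull-back of one of the pencils $Y_u^{\mathbf a}$ by a non-constant function $u$ on an $(n-2)$-fold.

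(a) Let $G=\{(\zeta_1,\dots,\zeta_4)\in\mu_k^4\mid\zeta_1\zeta_2\zeta_3\zeta_4=1\}$ act on the first four coordinates. In the chart $X_N=1$, put $y_i=X_i^k$ for $i\leq4$ and $w=X_1X_2X_3X_4$. The quotient by $G$ is
$$y_1+y_2+y_3+y_4=-P,\qquad y_1y_2y_3y_4=w^k,$$
where $P=P(w,X_5,\dots,X_{N-1},1)$. After dividing each $y_i$ by $-P$, this is the pull-back of $Y_u^{(4)}$ by the function $u=w^k/P^4$ of $(w,X_5,\dots,X_{N-1})$. This function is non-constant, since otherwise (1) would be a cone.

The holomorphic $n$-form on (1) that corresponds to $X_N^{k-N}$ under the residue map is $G$-invariant. It therefore descends to a resolution of the quotient, and Corollary 1 applies.

(b) Choose $1\leq a_j\leq k_j$ with $\sum_j(a_j-1)=3$. We fix the $n-2$ variables $y_{j,i}$ with $i>a_j$, and put $s_j=1-\sum_{i>a_j}y_{j,i}$. We divide the remaining variables of the $j$-th group by $s_j$. Then (4) becomes the pull-back of $Y_u^{\mathbf a}$, with the entries $a_j=1$ omitted, by the non-constant function
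$$u=z\Big/\prod_j\Big(s_j^{a_j}\prod_{i>a_j}y_{j,i}\Big).$$
Finally, $W_k^k$ is dominated by the quotient of (2) by $G$. So it is of Kuga type also at $\psi=0$. $\Box$

**Remark 2.** A Fano manifold is rationally connected, so its $H^n_{nr}(X,\mathbb Q)$ vanishes. Hence, for $n\geq3$, the space $H^n_{nr}(M_N^k,\mathbb Q)$ is zero if $k<N$ and infinite dimensional if $k\geq N$.

## 4 Proof of Theorem 1

We fix a prime $\ell$. For a finitely generated subfield $K\subset\mathbb C$, we denote by $\overline K$ its algebraic closure in $\mathbb C$.

### 4.1 Classes That Survive on Every Open Set

Let $X$ be defined over $K$. We embed $K$ in a finite extension $L$ of $\mathbb Q_\ell$, and extend this embedding to a field isomorphism $\mathbb C\cong\mathbb C_\ell$. For a Hodge-Tate representation $V$ of $\mathrm{Gal}(\overline L/L)$, put
$$V^{[n]}:=\big(V\otimes\mathbb C_\ell(n)\big)^{\mathrm{Gal}(\overline L/L)}.$$
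This functor is exact. For smooth projective $Y$ over $L$, the Hodge-Tate decomposition gives a functorial identification $H^n(Y,\mathbb Q_\ell)^{[n]}=H^0(Y,\Omega^n_Y)$. Let
$$\theta:H^n(X,\mathbb Z_\ell)\to H^0(X_{\mathbb C_\ell},\Omega^n)$$
be the projection to the corresponding summand, with the Tate twist trivialized.

We need the following local description of $\theta$. It is the map to the pro-étale cohomology of the completed structure sheaf $\widehat{\mathcal O}$, followed by the edge map to the global sections of $R^n\nu_*\widehat{\mathcal O}\cong\Omega^n$ [Sz, Theorem 3.20 and Proposition 3.23]. Suppose that $\mathrm{Spf}\,R$ is étale over the formal torus over $\mathcal O_{\mathbb C_\ell}$, and let $U_R$ be its generic fiber. Then the image of $H^n(U_R,\widehat{\mathcal O}^+)$ in $\Omega^n(U_R)$ is $c_n\Omega^n_R$, where the constant $c_n\neq0$ does not depend on $R$ [BMS, Lemma 6.4 and Theorems 8.3, 8.7].

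**Proposition 1.** *If $\alpha\in H^n(X,\mathbb Z_\ell)$ and $\theta(\alpha)\neq0$, then $\alpha$ is non-zero in $H^n(\mathbb C(X),\mathbb Z/\ell^e)$ for all large $e$.*

*proof)* Choose a closed unit polydisk, with coordinates $t_1,\dots,t_n$, as an affinoid open subset of the rigid analytic space of $X_{\mathbb C_\ell}$. On it, write $\theta(\alpha)=\varphi\prod_i dt_i/t_i$. The Gauss norm $\|\varphi\|$ is positive.

Suppose that $\alpha$ vanishes modulo $\ell^e$ on a non-empty Zariski open set $U$. Take an analytic function $b$ on the polydisk, of Gauss norm 1, which vanishes on the complement of $U$. Let $R$ be the completion of $\mathcal O_{\mathbb C_\ell}\langle t_1^{\pm1},\dots,t_n^{\pm1}\rangle[1/b]$.

Then $U_R\subset U$, so the restriction of $\alpha$ to $U_R$ is divisible by $\ell^e$. Hence $\varphi\in\ell^ec_nR$. The Gauss norm extends to $R$ and is at most 1 there. We obtain $\|\varphi\|\leq|\ell^ec_n|$, which bounds $e$ independently of $U$. $\Box$

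### 4.2 Complex Multiplication with Prescribed Galois Action

Let $C\subset\mathbb P^1\setminus\{0,1,\infty\}$ be a non-empty open subset defined over $K$, and let $E_c:y^2=x(x-1)(x-c)$ be the Legendre family. Fix $c_0\in C(\mathbb C)$. Let $\widehat\pi$ be the profinite completion of $\pi_1(C(\mathbb C),c_0)$.

**Proposition 2.** *Let $\mathcal F$ be a finite locally constant étale sheaf on $C$. Suppose that $g\in\widehat\pi$ acts on $H_1(E_{c_0},\mathbb Z/\ell^{s+e})$ as $1+\ell^s\mu$, where $\mu\in\mathrm{End}\,H_1(E_{c_0},\mathbb Z)$. Then there are*

- *a point $c\in C(\overline K)$ and a path from $c_0$ to $c$,*
- *an element $\sigma\in\mathrm{Gal}(\overline K/K(c))$,*
- *an endomorphism $\phi$ of $E_c$,*

*such that, after transport along the path, $\sigma$ acts on $\mathcal F_c$ as $g$, and $\phi$ acts on $H_1(E_c,\mathbb Z/\ell^e)$ as $\mu$.*

*proof)* We may enlarge $K$. So we may assume that there is a geometrically connected finite étale Galois cover $C'\to C$ over $K$ on which $\mathcal F$ and $E[\ell^{s+e}]$ are constant. Its Galois group is a quotient of $\widehat\pi$.

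We spread out these data over a smooth $\mathbb Z[1/2\ell]$-algebra $R_0$ with fraction field $K$, so that all fibers of $C'$ are geometrically connected. Choose a closed point of $\mathrm{Spec}\,R_0$, with residue field $\mathbb F$ of characteristic $p$. Lift the values of étale coordinates at this point to algebraically independent Witt vectors. By Hensel's lemma, this gives an embedding $R_0\subset W(\mathbb F)$. We extend it to $\overline K\subset\overline{\mathbb Q}_p$.

Now apply Chebotarev's theorem to the cover $C'_{\mathbb F}\to C_{\mathbb F}$. For large extensions $\mathbb F_q$ of $\mathbb F$, there are points $\bar c\in C(\mathbb F_q)$ with a lift $\bar c'\in C'(\overline{\mathbb F}_q)$ such that the Frobenius acts as $g$ in the trivialization defined by $\bar c'$. The number of these points tends to infinity with $q$. There are only finitely many supersingular points, so we can take $E_{\bar c}$ ordinary.

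The Frobenius endomorphism $F$ of $E_{\bar c}$ acts on the $\ell^{s+e}$-torsion as $1+\ell^s\mu$. Thus $F-1$ kills the $\ell^s$-torsion. Therefore $\bar\phi=(F-1)/\ell^s$ is an endomorphism, and it acts on the $\ell^e$-torsion as $\mu$.

An ordinary elliptic curve over $\mathbb F_q$ has a canonical lift over $W(\mathbb F_q)$, to which all its endomorphisms lift [Me, Appendix]. The canonical lift of $E_{\bar c}$ is $E_c$ for some $c\in W(\mathbb F_q)$ reducing to $\bar c$. It has complex multiplication, so $c$ is an algebraic number. Let $\phi$ lift $\bar\phi$, and let $c'\in C'(\overline K)$ be the point over $c$ that lifts $\bar c'$.

The field $K(c)$ lies in $W(\mathbb F_q)[1/p]$. Let $\sigma$ be the restriction to $\overline K$ of a Frobenius element over this local field. In the trivialization defined by $c'$, it acts as $g$. Since $C'(\mathbb C)$ is connected, this trivialization is the transport along a path from $c_0$ to $c$. $\Box$

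### 4.3 The Local System of Chains

Let $X$ be as in Theorem 1. We replace $T$ by a smooth projective model of a finite cover. We may then assume that $\mathcal E$ is generically the pull-back of the Legendre family by a non-constant morphism $T\to\mathbb P^1$.

Let $C\subset\mathbb P^1\setminus\{0,1,\infty\}$ be a non-empty open set over which this morphism is smooth. Its fibers $M_c$ are smooth projective of dimension $n-3$, possibly disconnected. We obtain a smooth projective family and a generically finite dominant rational map:
$$Z\to C,\qquad Z_c=M_c\times E_c\times E_c,\qquad f:Z\dashrightarrow X.$$

The sign changes and the interchange of the two factors $E_c$ generate a group $D\subset GL_2(\mathbb Z)$ of order 8, which acts on $Z$. Choose a smooth projective $D$-equivariant compactification $\overline Z$. Put
$$\epsilon=\frac18\sum_{w\in D}\det(w)\,w.$$
Every holomorphic $n$-form on $\overline Z$ is the product of a form on the base with the invariant differentials of the two elliptic curves. Hence $\epsilon$ is the identity on $H^0(\overline Z,\Omega^n)$.

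We introduce the following local systems on $C$:
$$\mathbb M_c=H_{n-3}(M_c,\mathbb Z),\qquad \mathbb V_c=\{\gamma\in\mathrm{End}\,H_1(E_c,\mathbb Z)\mid\mathrm{tr}\,\gamma=0\},\qquad \mathbb L=\mathbb M\otimes\mathbb V.$$
An element $\gamma\in\mathbb V_c$ is an endomorphism of the real torus $E_c$. The class
$$\kappa(\gamma)=[\mathrm{graph}(\gamma)]-[\mathrm{graph}(-\gamma)]\in H_2(E_c\times E_c,\mathbb Z)$$
is linear in $\gamma$. Over $\mathbb Q$, the map $\kappa$ identifies $\mathbb V_c$ with $\mathrm{Sym}^2H_1(E_c)=\epsilon H_*(E_c\times E_c)$. So the map
$$\iota:\mathbb L_c\to H_{n-1}(Z_c,\mathbb Z),\qquad \delta\otimes\gamma\mapsto\delta\times\kappa(\gamma)$$
identifies $\mathbb L_c\otimes\mathbb Q$ with $\epsilon H_{n-1}(Z_c,\mathbb Q)$. If $\gamma$ is holomorphic, then $\iota(\delta\otimes\gamma)$ is supported on the algebraic set
$$W_{c,\gamma}:=M_c\times\big(\mathrm{graph}(\gamma)\cup\mathrm{graph}(-\gamma)\big),$$
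which has codimension two in $\overline Z$.

These cycles need not bound in $\overline Z$, so we fix reference cycles. Every traceless integral matrix of positive determinant is a holomorphic endomorphism at one point of the upper half plane. Hence we can find points $c_1,c_2,c_3\in C$ and holomorphic $\gamma_i\in\mathbb V_{c_i}$ whose transports along suitable paths form a $\mathbb Q$-basis of one fiber. Put $W_0=\bigcup_iW_{c_i,\gamma_i}$.

A fixed positive multiple of $\iota$ then maps $\mathbb L_c$ to zero in $H_{n-1}(\overline Z,W_0)$. We replace $\iota$ by this multiple. We remove $c_1,c_2,c_3$ from $C$ and their fibers from $Z$, and keep $\overline Z$. We choose the base point $c_0$ in the new $C$.

For $c\in C$, put $U_c=\overline Z\setminus(Z_c\cup W_0)$. Then $H^n(U_c,\mathbb Z)=H_n(\overline Z,Z_c\cup W_0)$, and we have an exact sequence of local systems on $C$:
$$0\to B\to H^n(U_c,\mathbb Z)\xrightarrow{\ \partial\ }H_{n-1}(Z_c)\to H_{n-1}(\overline Z,W_0).$$
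Here $B=H_n(\overline Z,W_0)/\mathrm{Im}\,H_n(Z_c)$ is constant. Pulling back by $\iota$, we obtain an extension
$$0\to B\to\mathbb A\to\mathbb L\to0. \tag{6}$$

Let $\widehat H=\varprojlim_eH^n(\mathbb C(X),\mathbb Z/\ell^e)$. Restriction to the generic point, followed by $f_*$, defines a map
$$\rho:B\otimes\mathbb Z_\ell\to\widehat H,$$
which does not depend on $c$.

Suppose that $g_0\in\widehat\pi$ acts trivially on $\mathbb M_{c_0}\otimes\mathbb Z_\ell$ and on $H_1(E_{c_0},\mathbb Z_\ell)$. Then the operator $g_0-1$ on $\mathbb A_{c_0}\otimes\mathbb Z_\ell$ induces a homomorphism
$$v:\mathbb L_{c_0}\otimes\mathbb Z_\ell\to B\otimes\mathbb Z_\ell.$$

**Proposition 3.** *One can choose $g_0$ so that $\rho\circ v$ takes a value of infinite order.*

*proof)* Let $B'=\rho(B\otimes\mathbb Z_\ell)\otimes\mathbb Q$. Pushing out (6), we get an extension of continuous $\mathbb Q_\ell$-representations of $\widehat\pi$:
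$$0\to B'\to\mathbb A'\to\mathbb L_{c_0}\otimes\mathbb Q_\ell\to0. \tag{7}$$

We first show that (7) does not split. Transporting a chain along a path adds to it the tube swept out by its boundary. So, up to sign, the connecting map of (6) is
$$H_1(C,\mathbb L)\to H_1\big(C,H_{n-1}(Z_c)\big)=H_n(Z)/\mathrm{Im}\,H_n(Z_c)\to B.$$
The middle equality holds because $C$ is an affine curve. Over $\mathbb Q$, the image of this map is the image of $\epsilon H_n(Z,\mathbb Q)=\epsilon H^n_c(Z,\mathbb Q)$.

Take $K$ so that all our data are defined over it, and consider
$$\epsilon H^n_c(Z,\mathbb Q_\ell)\to H^n(\overline Z,\mathbb Q_\ell)\xrightarrow{\ f_*\ }H^n(X,\mathbb Q_\ell). \tag{8}$$
This composite is surjective after applying $(\cdot)^{[n]}$, for three reasons.

- The cokernel of $H^n_c(Z)\to H^n(\overline Z)$ embeds in the $H^n$ of a resolution of $\overline Z\setminus Z$ [De, 8.2.7]. This resolution has dimension less than $n$, so it carries no $n$-forms.
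- The projector $\epsilon$ is the identity on $H^n(\overline Z,\mathbb Q_\ell)^{[n]}$.
- The map $f_*$ is surjective on the $[n]$-parts. Indeed, these parts are birational invariants, and push-forward by a generically finite morphism is surjective.

Since $H^0(X,\Omega^n)\neq0$, the map $\theta$ is non-zero on the image of (8). By Proposition 1, applied to all non-zero multiples of a class, the connecting map $H_1(C,\mathbb L)\to B'$ is non-zero. Hence (7) does not split.

Now let $\mathcal G$ be the image of $\widehat\pi$ in the automorphism group of $(\mathbb M_{c_0}\otimes\mathbb Z_\ell)\oplus H_1(E_{c_0},\mathbb Z_\ell)$. It is a compact $\ell$-adic Lie group. By [De, 4.2.9], the Zariski closure of the rational monodromy group has semisimple Lie algebra. A linear Lie algebra and its algebraic hull have the same derived algebra, so $\mathrm{Lie}\,\mathcal G$ is semisimple.

By Weyl's theorem and averaging over a finite quotient, every continuous finite dimensional $\mathbb Q_\ell$-representation of $\mathcal G$ is semisimple. Thus the action on $\mathbb A'$ does not factor through $\mathcal G$. Any element of $\ker(\widehat\pi\to\mathcal G)$ that acts non-trivially on $\mathbb A'$ can be taken as $g_0$. $\Box$

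### 4.4 End of the Proof

Fix $g_0$ as in Proposition 3. Let $h$ run over the conjugates in $\pi_1(C(\mathbb C),c_0)$ of a small loop around $0$. Each $h$ acts on $H_1(E_{c_0},\mathbb Z)$ as $1+\nu_h$, with $\nu_h\neq0$ and $\nu_h^2=0$. The $\nu_h$ span $\mathbb V_{c_0}\otimes\mathbb Q$, since this representation is irreducible.

So there are $h$ and $\delta\in\mathbb M_{c_0}$ such that
$$\xi:=\rho\big(v(\delta\otimes\nu_h)\big)\in\widehat H$$
has infinite order. We choose $e$ so that $2\xi$ is non-zero in $H^n(\mathbb C(X),\Lambda)$, where $\Lambda=\mathbb Z/\ell^e$.

Assume that $\mathcal N(X)/\ell$ is finite. Then $\mathcal N(X)$ has finite image in $H^n(\mathbb C(X),\Lambda)$. By specialization, the étale cohomology $H^n(\overline K(X),\Lambda)$ injects into $H^n(\mathbb C(X),\Lambda)$. Each of its elements has an open stabilizer in $\mathrm{Gal}(\overline K/K)$. After a finite extension of $K$, we therefore have:

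$(*)$ *$\mathrm{Gal}(\overline K/K)$ fixes every element of $H^n(\overline K(X),\Lambda)$ that is the reduction of an element of $\mathcal N(X)$.*

The open sets $U_c$ form a family over $C$ which is defined over $K$ and is topologically locally trivial. By the comparison theorem, the groups $H^n(U_c,\Lambda)$ are the stalks of a finite locally constant étale sheaf $\mathcal F$ on $C$.

Choose $j\geq1$ such that $h^j$ acts trivially on $\mathcal F_{c_0}$, and write $j=\ell^sj'$ with $\ell\nmid j'$. The element $g=g_0h^j$ acts on $\mathcal F_{c_0}$ as $g_0$. It acts on $H_1(E_{c_0},\mathbb Z_\ell)$ as $1+\ell^sj'\nu_h$.

We apply Proposition 2 with $\mu=j'\nu_h$, and obtain $c$, $\sigma$, $\phi$ and a path. We identify the fibers at $c$ and $c_0$ along this path. The element $\gamma=2\phi-\mathrm{tr}\,\phi$ of $\mathbb V_c$ is holomorphic. Since $\mathrm{tr}\,\nu_h=0$, it satisfies
$$\gamma\equiv2j'\nu_h\pmod{\ell^e}. \tag{9}$$

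Lift $\delta\otimes\gamma$ to $\mathbb A_c$, and let $\Gamma\in H_n(\overline Z,Z_c\cup W_0)$ be the image of the lift. The part of its boundary in $Z_c$ is homologous to a cycle in $W_{c,\gamma}$. So $\Gamma$ comes from $H_n(\overline Z,W_{c,\gamma}\cup W_0)$. It is therefore unramified, and $f_*\Gamma\in\mathcal N(X)$.

Let $\overline\Gamma\in\mathcal F_c=H^n(U_c,\Lambda)$ be the reduction of $\Gamma$. Since $U_c$ is defined over $K(c)$, the class $f_*\overline\Gamma$ lies in $H^n(\overline K(X),\Lambda)$. The automorphism $\sigma$ acts on $\mathcal F_c$ as $g_0$, so
$$\sigma\overline\Gamma-\overline\Gamma=v(\delta\otimes\gamma)\quad\text{in }\mathcal F_c.$$
Restriction to the generic point and $f_*$ commute with $\sigma$. Using (9), we obtain
$$\sigma(f_*\overline\Gamma)-f_*\overline\Gamma=2j'\xi\neq0\quad\text{in }H^n(\mathbb C(X),\Lambda).$$
This contradicts $(*)$, and Theorem 1 is proved. $\Box$

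## Appendix A. Direct Integration for Calabi-Yau 5-folds

In this appendix, the boundaries are middle-dimensional algebraic cycles, as in [MW, JS]. We use graphs of isogenies between two different K3 pencils. This is a non-rigid analogue of the construction in [Sc1].

**Theorem 3.** *Let $\mathbf k$ be one of*
$$(4,4),\quad(2,3,4),\quad(2,2,2,4),\quad(2,2,3,3),\quad(2,2,2,2,3),\quad(2,2,2,2,2,2).$$
*For every transcendental $z$, the Griffiths group of 2-cycles on the 5-fold $W_z^{\mathbf k}$ has infinite rank.*

*proof)* We construct the cycles, compute their tensions near $z=0$, and then specialize $z$.

**The cycles.** Each $\mathbf k$ is the union of two sequences $\mathbf a,\mathbf a'$ from Lemma 1. Let $S_u$ and $S'_{u'}$ be the two K3 pencils, with residue forms $\omega_u$ and $\omega'_{u'}$. We take a model $W$ that contains, as an open set, the smooth family $S_u\times S'_{z/u}$ over the complement of a finite set in the $u$-line. Its holomorphic 5-form is
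$$\Omega=\omega_u\wedge\omega'_{z/u}\wedge\frac{du}{u}.$$

By Lemma 1, the generic transcendental part of $H_2(S_u,\mathbb Q)$ is $\mathrm{Sym}^2H_1(E,\mathbb Q)$. Near $u=0$, we can therefore choose a rational basis and rescale $\omega_u$ by a constant so that its periods are $\varpi$, $\varpi\tau$, $\varpi\tau^2$. Here $\tau$ is a period ratio of a curve isogenous to $E$, and
$$\varpi=1+\beta u+O(u^2),\qquad 2\pi i\,\tau=\log(\lambda u)+\alpha u+O(u^2),$$
with $\lambda\neq0$. By (5), $\beta=\prod_ja_j!\neq0$. We use primes for the second pencil.

For an integer $m\geq3$, let $\gamma_m$ be the flat rational class in $H_4(S_u\times S'_{z/u})$ that lies in the product of the transcendental parts and has period $\varpi\varpi'(\tau'-m\tau)^2$. At a point $u_m$ where $\tau'(z/u_m)=m\tau(u_m)$, the curves $E$ and $E'$ are isogenous. There $\gamma_m$ is the class of an algebraic 2-cycle $C_m$ with rational coefficients. To construct it, we take the square of the graph of the isogeny in $E^2\times E'^2$, apply the projector $\epsilon$ in both factors, and push forward by the maps of Lemma 1.

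Put $u_*=\sqrt z$. The integral of $\Omega$ over the tube swept out by $\gamma_m$ from $u_*$ to $u_m$ is, up to the common factor $(2\pi i)^{-2}$,
$$\mathcal T_m(z)=\int_{u_*}^{u_m}L(u)^2\,\varpi(u)\,\varpi'(z/u)\,\frac{du}{u},\qquad L(u)=2\pi i\big(\tau'(z/u)-m\tau(u)\big). \tag{10}$$

**The integration.** Let $z\to0$ along a ray, and put
$$w=|z|^{1/(m+1)},\qquad L_0(u)=\log(\lambda'z/u)-m\log(\lambda u).$$
The equation $L=0$ has a solution
$$u_m=r_mz^{1/(m+1)}+O(w^2),\qquad r_m\neq0,$$
and $L_0(u_m)=O(w)$. We integrate along the straight segment in $\log u$. On this segment $u=O(w)$, and $z/u=O(w^2)$ because $m\geq3$. Hence
$$L^2\varpi\varpi'=L_0^2+u\,(\beta L_0^2-2m\alpha L_0)+O(w^2|\log w|^2).$$
Since $dL_0=-(m+1)\,du/u$, we have the primitives
$$\int L_0^2\,\frac{du}{u}=-\frac{L_0^3}{3(m+1)},\qquad \int L_0\,du=u\,(L_0+m+1),$$
$$\int L_0^2\,du=u\,\big(L_0^2+2(m+1)L_0+2(m+1)^2\big).$$
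Substituting them into (10), we obtain
$$\mathcal T_m(z)=\frac{L_0(u_*)^3}{3(m+1)}+2(m+1)\big((m+1)\beta-m\alpha\big)\,r_m\,z^{\frac1{m+1}}+O(w^2|\log w|^3). \tag{11}$$

The first term is a polynomial in $\log z$. The coefficient of the second term vanishes for at most one $m$, which we discard. The remaining functions $\mathcal T_m$ are linearly independent. Indeed, in a linear relation the polynomials in $\log z$ must cancel. The term $z^{1/(m+1)}$ with the largest $m$ then dominates all the others.

**Specialization.** Each $u_m$ satisfies a modular equation, so it is an algebraic function of $z$. Neither $u_m$ nor $z/u_m$ is constant. Hence $C_m$ and its tube can be continued along any path that avoids a finite set of values of $z$, depending on $m$.

We choose the ray so that it avoids all these finite sets. All $\mathcal T_m$ are then analytic along the whole ray. Each non-zero rational linear combination has only countably many zeros on it. So there is a transcendental $z_0$ on the ray at which the numbers $\mathcal T_m(z_0)$ are linearly independent over $\mathbb Q$.

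Let $W$ be the model at $z_0$, and let $F_*$ be its fiber over $u_*$. The homologically trivial cycles $\sum_mb_mC_m$ correspond to a subspace of finite codimension in the space of finite rational sequences $(b_m)$. If such a cycle is the boundary of a chain $\Gamma$, then
$$\int_\Gamma\Omega\equiv(2\pi i)^{-2}\sum_mb_m\mathcal T_m(z_0)$$
modulo the periods of $\Omega$ over $H_5(W,F_*;\mathbb Q)$. These periods form a finite dimensional $\mathbb Q$-vector space. So the map $\partial\Gamma\mapsto\int_\Gamma\Omega$ has image of infinite rank in $\mathbb C$ modulo the rational periods of $\Omega$.

This map is a component of the Abel-Jacobi map. It vanishes on algebraically trivial cycles, since they bound chains inside 3-dimensional subvarieties. It is also compatible with birational correspondences. Thus the theorem holds for every smooth projective model at $z_0$. Finally, every transcendental $z$ is carried to $z_0$ by an automorphism of $\mathbb C$, which preserves the rank of the Griffiths group. $\Box$

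**Remark 3.** In [Wa, JS], the leading power $z^{1/2}$ of the tension reflects the group $H_1=\mathbb Z/2$ of the real locus. Formula (11) suggests that these six complete intersections contain Lagrangian branes whose first homology has torsion of unbounded order. We have not constructed such branes.
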